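# Dynamic minimum spanning forest in subpolynomial worst-case time, without expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nanongkai, Saranurak and Wulff-Nilsen proved that a minimum spanning forest can be maintained under edge insertions and deletions by a Las Vegas algorithm with $n^{o(1)}$ worst-case update time. We give a short, elementary proof of a stronger statement: there is a deterministic algorithm with worst-case update time $2^{O(\sqrt{\log n})}$. The algorithm uses only sorting, balanced search trees and standard dynamic trees.

## 1. Introduction

An undirected weighted simple graph on $n$ vertices undergoes edge insertions and deletions. After each update we must report the changes to its minimum spanning forest (MSF).

### Previous results

Frederickson [Fre85], combined with sparsification [EGIN97], gave $O(\sqrt n)$ worst-case update time. Holm, de Lichtenberg and Thorup [HLT01] gave polylogarithmic amortized time. Wulff-Nilsen [Wul17] obtained Las Vegas worst-case time $O(n^{1/2-\varepsilon})$, as did Nanongkai and Saranurak [NS17] for unweighted spanning forests. The theorem we reprove is the following.

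**Theorem** (Nanongkai, Saranurak, Wulff-Nilsen [NSW17, Theorem 1.1]). *There is a Las Vegas dynamic MSF algorithm that answers each update in time $n^{O(\log\log\log n/\log\log n)}=n^{o(1)}$, both in expectation and with high probability.*

Chuzhoy et al. [CGL+20] obtained deterministic $n^{o(1)}$ time by supplying that algorithm with a deterministic expander decomposition. For unweighted connectivity there are simpler or faster algorithms [KKM13, GRST21, MP26], but they do not maintain an exact MSF.

Recently Meierhans, Probst Gutenberg and Yeh [MPY26] obtained polylogarithmic worst-case time for MSF with high probability. Theirs is the fastest algorithm known and, to my knowledge, the simplest existing route to the theorem. It uses near-linear-time expander decomposition, worst-case expander pruning [MPS25], a recursive MSF sparsifier built on these two tools, and a dynamic hierarchy of contracted graphs.

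### What is new

**Theorem 1.** *There is a deterministic algorithm that maintains the MSF of an $n$-vertex graph under any sequence of edge insertions and deletions in $2^{O(\sqrt{\log n})}$ worst-case time per update. An initial graph with $m_0$ edges is preprocessed in time $O(n\log n)+m_0\,2^{O(\sqrt{\log n})}$.*

Since $2^{O(\sqrt{\log n})}=n^{O(1/\sqrt{\log n})}$ and the bound holds with certainty, this implies the theorem of [NSW17] in full, with a smaller $o(1)$ term. It does not match the randomized polylogarithmic bound of [MPY26].

The main contribution is the proof. It needs no expander decomposition, pruning, flows, degree reduction, recursive data structure or probability. It consists of three short lemmas.

Call a cycle a *witness* for an edge $f$ if $f$ is its heaviest edge. While the witness is intact, $f$ cannot enter the MSF. If every non-tree edge has a witness and every edge lies on few witnesses, then a deletion leaves only a few candidates for the replacement edge. We arrange this as follows.

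1. Repeated pairing finds many edge-disjoint closed walks in any moderately dense multigraph (Lemma 2).
2. Applying this to blocks of an Euler tour of the MSF gives witnesses with little overlap, for any set of non-tree edges (Lemma 3).
3. Edges that may need a new witness are written in a log. Witnesses for dyadic intervals of the log are computed in the background, and no replacement edge is missed (Lemma 4).

### Sources of ideas

Certifying omitted edges by low-congestion paths, and recalling them when a path breaks, appears for connectivity in [MP26]. Low-congestion cycle bases appear in [FH21], and are used for fault-tolerant connectivity labels in [LPS26].

Lemma 2 is a weak form of short cycle decomposition [CGP+18, LSY19, PY19]. Our direct proof is modelled on the digit-by-digit pairing of Blum, Kalai and Wasserman [BKW03].

Euler tours are cut into blocks in [KKPT16]. Background rebuilding at dyadic scales goes back to [OvL81], and logarithmically many groups of non-tree edges are used for MSF in [HLT01, Wul17]. No result from the papers in this subsection is assumed.

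## 2. Conventions and textbook tools

We use a RAM with $O(\log n)$-bit words in which weights are compared in constant time. An edge is identified by its weight and its endpoints. Ties in weight are broken by endpoints, so the MSF is unique.

Let $m$, with $2\le n\le m\le n^2$, be an upper bound on the number of edges present at any time. One can always take $m=n^2$. Put
$$h=\big\lceil\sqrt{\log_2 m}\,\big\rceil,\qquad K=2^h .$$
Then $K^h\ge m$ and $K=2^{O(\sqrt{\log n})}$.

**MSF facts.** Let $F$ be the MSF of $G$. The edges of $G\setminus F$ are the *non-tree edges*.

- The heaviest edge of a cycle of $G$ is not in $F$.
- Each non-tree edge $g$ is the heaviest edge of its *fundamental cycle* $C_g$, the unique cycle in $F+g$.
- After an insertion of $e$, the new MSF is $F+e$, minus the heaviest edge of its cycle if it has one.
- After a deletion of $e$, the new MSF is $F-e$, plus the lightest remaining edge that joins two different trees of $F-e$, if there is one. This is the *replacement edge*.

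**Dynamic trees** [ST83]. A weighted forest can be maintained under links and cuts, with queries "are $u,v$ connected?" and "which is the heaviest edge on the path from $u$ to $v$?". Each operation takes deterministic $O(\log n)$ worst-case time.

**Euler-tour trees** [HK99, Tar97]. For each tree of a forest $F$, take a closed walk that traverses every edge once in each direction, and also traverses a dummy loop once at every vertex. Store it as a list in a balanced search tree. A link or cut takes $O(1)$ splits and joins, hence $O(\log n)$ worst-case time.

The *position* of a list entry is the pair (address of the root of its search tree, rank in its list). Positions are ordered lexicographically and can be read in $O(\log n)$ time without changing the structure. The position of a vertex is that of its loop.

For $e\in F$, let $J_e$ be the set of vertices positioned between the two traversals of $e$. This is one of the two parts into which removing $e$ splits its tree. Hence, for every non-tree edge $g$,
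$$e\in C_g\iff g\text{ has exactly one endpoint in }J_e. \tag{1}$$

## 3. Closed walks by pairing

Call a set of edges of a multigraph *even* if every vertex has even degree in it. A loop counts twice.

**Lemma 2.** *Given a multigraph with $q\le m$ vertices $0,\dots,q-1$ and $k\le m$ edges, loops allowed, one can find at least $k/K-qK$ disjoint nonempty even sets in time $O(k\log n)$.*

*Proof.* Write each vertex with $h$ digits in base $K$. After step $j$ we will have $k_j$ edge-disjoint nonempty walks, none repeating an edge, such that the two ends of each walk agree in their first $j$ digits. Initially each edge is a walk, directed arbitrarily, so $k_0=k$.

In step $j=1,\dots,h$, give a walk from $u$ to $v$ the key
$$(u,\ j\text{-th digit of }v).$$
Pair up walks with equal keys, discarding at most one walk for each of the $qK$ keys. Replace each pair, say from $u$ to $v$ and from $u$ to $v'$, by the combined walk from $v$ through $u$ to $v'$.

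Both $v$ and $v'$ agree with $u$ in the first $j-1$ digits, and they agree with each other in digit $j$. So the invariant is preserved.

We have $k_j\ge (k_{j-1}-qK)/2$, and therefore $k_h\ge k/2^h-qK=k/K-qK$. After step $h$ every walk is closed, so its edge set is even.

Store a walk as its two ends and an unordered linked list of its edges. Then step $j$ is a sort of $k_{j-1}$ keys followed by constant work per pair. Since $k_j\le k_{j-1}/2$, the total time is $O(k\log n)$. ∎

## 4. Witnesses with little overlap

**Lemma 3.** *There is a bound $\kappa=O(K^3\log n)$ for which the following holds. Let $F$ be the MSF of $G$, stored in Euler-tour trees that are left unchanged, and let $N$ be any set of non-tree edges. In time $O(1+|N|K\log n)$ one can build a table with two properties.*

1. *Given any edge $e$, it returns a list $L(e)$ of at most $\kappa$ edges in time $O(\kappa\log n)$.*
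2. *Every $f\in N$ is the heaviest edge of a cycle $W_f$ of $G$ such that $f\in L(e)$ for all $e\in W_f$.*

The cycles $W_f$ are needed only in the analysis and are never written down.

*Proof.* **Construction.** Put $D=6K^2$. Initially all edges of $N$ are *pending*. While the number $k$ of pending edges is at least $D$, perform the following round.

- Sort the $2k$ ends of the pending edges by the positions of their vertices, breaking ties arbitrarily. Cut the sorted array into consecutive *blocks* of $D$ ends, the last possibly shorter. There are $q=\lceil 2k/D\rceil\le 3k/D$ blocks.
- Regard the blocks as the vertices of a multigraph in which each pending edge joins the blocks holding its two ends. Lemma 2 gives at least
$$\frac kK-qK\ \ge\ \frac{k}{2K}$$
disjoint nonempty sets $X$ of pending edges, each with an even number of ends in every block.
- Call the heaviest edge of each set $X$ its *owner*. The owners cease to be pending.

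Each round removes at least a $1/(2K)$ fraction of the pending edges. So there are $O(K\log n)$ rounds, and the values of $k$ sum to at most $2K|N|$. A round takes $O(k\log n)$ time, which gives the construction bound.

For each round, keep its sorted array and a dictionary mapping each edge of each set $X$ to the owner of $X$.

**Queries.** The list $L(e)$ contains the fewer than $D$ edges that are still pending at the end. Each round contributes further edges as follows.

- If $e\notin F$, add the owner of the set containing $e$, if there is such a set.
- If $e\in F$, the ends whose vertices lie in $J_e$ form a contiguous *run* of the sorted array. Find it by binary search. If it is nonempty, call the blocks containing its first and last entries the *boundary blocks*. Add the owner of every set that has an end in a boundary block.

The sets of one round are disjoint, so a round contributes at most $2D$ edges and takes $O(D\log n)$ time. This proves property 1, with $\kappa=O(DK\log n)=O(K^3\log n)$.

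**Witnesses.** If $f$ is still pending at the end, then it is in every list, and we take $W_f=C_f$. Otherwise $f$ owns a set $X$ in some round. Let $Z$ be the symmetric difference of the fundamental cycles $C_g$ for $g\in X$.

The set $Z$ is even, so it is an edge-disjoint union of cycles of $G$. Also $Z\setminus F=X$, so one of these cycles contains $f$. Call it $W_f$. Every edge of $Z$ lies on some $C_g$ with $g\in X$. It is therefore no heavier than $g$, which is no heavier than $f$. So $f$ is the heaviest edge of $W_f$.

Now let $e\in W_f$. If $e\notin F$, then $e\in X$, so $f\in L(e)$.

If $e\in F$, then $e$ lies on $C_g$ for an odd number of $g\in X$. By (1), $X$ has an odd number of ends in the run of $e$. Every block other than a boundary block lies wholly inside or wholly outside the run, and holds an even number of ends of $X$. So $X$ has an end in a boundary block, and again $f\in L(e)$. ∎

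## 5. The dynamic algorithm

Start from the empty graph $G_0$. Let $G_t$ and $F_t$ be the graph and the maintained forest after update $t$. We keep:

- the current forest, in dynamic trees;
- the current edges, in a balanced search tree and also in a *queue*, implemented as a doubly linked list;
- a *log* that records each update $t$, the changes it made to the forest, and a list $A_t$ of edges defined below.

Informally, $A_t$ holds the edges that may need a new witness at time $t$. It may also contain duplicates, tree edges and edges that are no longer present.

### Background jobs

For every power of two $T$ with $1\le T\le m$, and every positive multiple $b$ of $T$, there is a *job* $(T,b)$. It is active during updates $b+1,\dots,b+6T$. Thus at most six jobs per value of $T$ are active at once, and $O(\log n)$ in all. A job has two phases.

**Build.** Spreading the work evenly over updates $b+1,\dots,b+T$, the job builds the table of Lemma 3 for $G_b$, $F_b$ and
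$$N=(A_{b-T+1}\cup\dots\cup A_b)\cap(G_b\setminus F_b).$$

For this it needs a private copy of $G_b$ and $F_b$, held in search trees and Euler-tour trees. It takes over the copy of job $(T,b-6T)$, which has just ended, or a copy of the empty graph if $b\le 6T$. The build begins by replaying at most $6T$ logged updates, with their forest changes, on this copy. The copy then stays unchanged until the job ends.

**Report.** This phase begins in update $b+T$, once the build has finished. In each update $t=b+T,\dots,b+6T$, the job reads the two oldest of the updates $b+1,\dots,t$ that it has not yet read, or all of them if fewer remain. For each one that deletes an edge $e$, it *reports* the edges of $L(e)$.

After update $b+T+j$, the number of unread updates is $\max(0,T-2-j)$. Therefore:

> **(∗)** If $2T-1\le t-b\le 6T$, then after its work in update $t$, job $(T,b)$ has read all of the updates $b+1,\dots,t$.

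### Processing update $t$

1. Apply the update to the edge set. An inserted edge joins the back of the queue, and a deleted edge leaves the queue.
2. Let every active job do its work for this update. Let $A_t$ be the list of all edges reported.
3. If the queue is nonempty, add its front edge to $A_t$ and move that edge to the back.
4. Update the forest and output the changes.
   - *Insertion of $e$.* If $e$ joins two different trees, link it. Otherwise let $g$ be the heaviest edge of the cycle in $F_{t-1}+e$. Set $F_t=F_{t-1}+e-g$ and add $g$ to $A_t$.
   - *Deletion of $e$.* If $e$ is a tree edge, cut it. Then link the lightest edge of $A_t\cap G_t$ that joins two different trees, if there is one.

### Correctness

**Lemma 4.** *For every $t$, $F_t$ is the MSF of $G_t$.*

*Proof.* We use induction on $t$. Insertions follow the rule of Section 2. So it suffices to show that if update $t$ is a deletion with replacement edge $f$, then $f\in A_t$. Suppose that $f\notin A_t$.

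The edge $f$ is a non-tree edge at time $t-1$. An edge becomes a non-tree edge only as the edge $g$ of an insertion, and it is then logged. So there is a last time $s<t$ with $f\in A_s$, and
$$f\in G_r\setminus F_r\quad\text{for } s\le r<t,\qquad\qquad f\notin A_r\quad\text{for } s<r\le t. \tag{2}$$

At time $s$, fewer than $m$ edges are ahead of $f$ in the queue. By (2), each of the updates $s+1,\dots,t$ decreases this number. Hence $t-s<m$.

Let $T$ be the largest power of two with $3T-2\le t-s$. It exists because $t-s\ge1$, and it satisfies $T\le m$ and $t-s<6T$. Let $b$ be the least multiple of $T$ with $b\ge s$. Then $s\le b\le s+T-1$, so
$$2T-1\le t-b\le 6T .$$
In particular $s\le b<t$. By (2), $f$ is a non-tree edge at time $b$. Since also $f\in A_s$, it belongs to the set $N$ of job $(T,b)$.

Let $W_f\subseteq G_b$ be the cycle given by Lemma 3 for this job. Its heaviest edge $f$ is in the MSF of $G_t$, so $W_f$ is not contained in $G_t$. Thus one of the updates $b+1,\dots,t$ deleted an edge $e\in W_f$.

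By (∗), the job read that update at some time $r$ with $b<r\le t$, and reported $L(e)$. Since $f\in L(e)$, we get $f\in A_r$ with $s<r\le t$. This contradicts (2). ∎

### Running time

In one update, each of the $O(\log n)$ active jobs reports at most $2\kappa$ edges, and steps 3 and 4 add at most two more. Hence every list satisfies
$$|A_t|\le B,\qquad\text{where } B=O(\kappa\log n)=O(K^3\log^2 n).$$
The bound $\kappa$ does not depend on $|N|$. So feeding reported edges into later jobs cannot make the lists grow.

Consider the build of job $(T,b)$. Replaying the log takes $O(T\log n)$ time. Forming $N$ takes $O(TB\log n)$ time, and $|N|\le TB$. Building the table takes $O(TBK\log n)$ time by Lemma 3. So a fixed budget of $O(BK\log n)$ machine steps in each of $T$ updates completes the build.

Summing over the active jobs, builds cost $O(BK\log^2 n)$ per update. All table queries together cost $O(B\log n)$, as do steps 1, 3 and 4. Every update therefore takes time
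$$O(K^4\log^4 n)=2^{O(\sqrt{\log n})}.$$

**Initialization and memory.** Creating the $O(\log n)$ copies of the empty graph takes $O(n\log n)$ time. The edges of an initial graph are then inserted one at a time.

Only the last $7m$ entries of the log are ever read, so the log is a circular buffer. Each job reuses the memory of the job whose copy it takes over, and jobs of scale $T$ are scheduled by a counter modulo $6T$. The space is therefore $m\,2^{O(\sqrt{\log n})}$ words, and $O(\log n)$-bit words suffice however long the update sequence is.

Together with Lemma 4, this proves Theorem 1. ∎
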